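# The Assouad dimension of typical self-affine sets and of the Weierstrass graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** For Lebesgue almost every strongly separated planar self-affine set, of affinity dimension $s$, we prove that every line meets the set in dimension at most $\max\{0,s-1\}$, and that the Assouad dimension equals $s$ when $s\ge1$. This answers a question of Bárány, Käenmäki and Yu. We prove a corresponding theorem in $\mathbb R^d$ for Baire typical dominated systems. We also show that the graph of $\sum\lambda^n\cos(2\pi b^nx)$ has Assouad dimension $2+\log_b\lambda$ for every integer $b\ge2$ and every $\lambda\in(1/b,1)$, answering a question of Fraser for these functions. The main tool is a structure theorem for ergodic processes whose projection to a line loses entropy.

## 1. Introduction

Let $N_r(E)$ be the least number of $r$-balls covering $E$. The Assouad dimension $\dim_A X$ of a compact set is the infimum of those $\gamma$ for which
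$$N_r(X\cap B(x,R))=O\big((R/r)^\gamma\big)$$
uniformly in $x$ and $0<r<R<1$. Restricting to $r\le R^{1+\delta}$ and then letting $\delta\to0$ gives the quasi-Assouad dimension. Always $\dim_H\le\overline{\dim}_B\le\dim_{qA}\le\dim_A$.

Let $f_i(x)=A_ix+t_i$, $i\in\Lambda$, be $N\ge 2$ invertible affine contractions of $\mathbb R^d$ with attractor $X$. The *strong separation condition* (SSC) says that the sets $f_i(X)$ are disjoint. For a word $u$, write $f_u$ and $A_u$ for the corresponding compositions. Let $\alpha_1\ge\alpha_2\ge\cdots$ denote singular values, and put
$$\sigma_i=\min\{1,(\sigma-i+1)^+\},\qquad \varphi^\sigma(A)=\prod_i\alpha_i(A)^{\sigma_i},\qquad P_0(\sigma)=\lim_n\frac1n\log\sum_{u\in\Lambda^n}\varphi^\sigma(A_u).$$
Under the SSC, $\sum|\det A_i|<1$, so $P_0$ has a unique zero $s\in(0,d)$, the *affinity dimension*. The system is *dominated* if for some $\tau<1$ we have $\alpha_{k+1}(A_u)=O(\tau^{|u|}\alpha_k(A_u))$ for all $u$ and all $k<d$. Domination and the SSC are open conditions.

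### Previous results

Fraser, Miao and Troscheit [FMT] found that in several random models the Assouad dimension is generically as large as possible. They observed that this principle must fail in Falconer's model of self-affine sets with random translations [Fa]. Following [Fr1, Question 4.3], they asked for the generic value there.

The Hausdorff dimension is now well understood. Under separation and irreducibility assumptions it equals $s$, by Bárány, Hochman and Rapaport [BHR] in the plane and by Li, Pan and Zhang [LPZ] in $\mathbb R^d$.

For planar sets other than carpets, the best results express the Assouad dimension through the unknown dimension of the largest slice [BKR, BKY, AR]. For dominated irreducible planar systems with the SSC and $s\ge1$, Bárány, Käenmäki and Yu proved $\dim_AX<2$ and gave an example with $\dim_AX>s$. They asked whether typically all slices have dimension at most $(s-1)^+$, and whether typically $\dim_AX=s$ when $s\ge1$ [BKY, §1.3].

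Such sharp slicing bounds were proved for homogeneous self-similar sets and their products by Shmerkin [Sh] and Wu [Wu], in their solutions of Furstenberg's conjecture. Shmerkin and Usuki [SU] recently treated non-homogeneous self-similar systems. In these results the linear parts commute.

The Hausdorff dimension of Weierstrass graphs with integer base was found by Shen [She] and by Ren and Shen [RS]. Their Assouad dimension is asked for in [Fr2, Question 17.11.1]. Bounds appear in [CG] and [YSLL], and the latter records the question as open.

### New results

**Theorem A.** *Let $B_1,\dots,B_N\in GL_2(\mathbb R)$ satisfy $\max\|B_i\|=1$, and suppose no nonempty product of them is a scalar matrix. For Lebesgue almost every $(\lambda,t)\in(0,1)\times\mathbb R^{2N}$, if the system $f_i(x)=\lambda B_ix+t_i$ satisfies the SSC, then:*

1. *$\overline{\dim}_B(X\cap F)\le(s-1)^+$ for every line $F$;*
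2. *$\dim_HX=\dim_{qA}X=s$;*
3. *$\dim_AX\le\max\{s,1\}$, so $\dim_AX=s$ if $s\ge1$.*

*In particular, 1–3 hold for Lebesgue almost every planar system with the SSC.*

If $s<1$ and the system is dominated and irreducible, then by [BKY] either $X$ is Ahlfors regular or $\dim_AX\ge1$. In the second case, Theorem A gives the typical value $\dim_AX=1$.

**Theorem B.** *Let $d\ge2$. A residual subset of the dominated systems in $\mathbb R^d$ with the SSC satisfies*
$$\dim_HX=\dim_{qA}X=s,\qquad \dim_AX\le\max\{s,d-1\},$$
*and $\overline{\dim}_B(X\cap F)\le(s-k)^+$ for every affine subspace $F$ of codimension $k$ in a strong stable direction (defined in §6). For $d=2$, conclusions 1–3 hold on a residual subset of all systems with the SSC.*

**Theorem C.** *Let $b\ge2$ be an integer, let $\lambda\in(1/b,1)$, and let $\phi$ be real analytic and $\mathbb Z$-periodic. Suppose $W(x)=\sum_{n\ge0}\lambda^n\phi(b^nx)$ is not real analytic, as is the case for $\phi(x)=\cos2\pi x$. Then the graph of $W$ over $[0,1]$ has Assouad dimension $D=2+\log_b\lambda$. Moreover, for every Lipschitz function $g$,*
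$$\dim_A\{x\in[0,1]:W(x)=g(x)\}\le D-1 .$$

We do not treat overlapping self-affine sets. For $d\ge3$, we do not know whether "residual" can be replaced by "almost every".

### Method

Following Furstenberg [Fu], a large slice produces an ergodic process with large entropy along slices. Nothing else is known about this process, so we need a substitute for Hochman's entropy increase argument [Ho] that does not use independence. For self-similar systems on the line, Jordan and Rapaport [JR] obtained one from [Sh].

Our substitute is Theorem 3.1. If a projection has less than full entropy, one can condition on a factor that determines the projection and preserves almost all the entropy along its fibres. This forces cylinders to align with arbitrarily high exponential precision, which we then exclude.

The factor is a smoothed leafwise measure, centred at the random point. The use of sceneries as factors is inspired by [HS], and the analysis of translation symmetries by measure rigidity [EL]. Proposition 7.1 adapts an idea from [HR]. Proposition 8.1 compares several stable flags, in the spirit of [LX] and [LPZ].

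## 2. Entropy preliminaries

Let $(\Omega,\mathbb P,T)$ be an invertible ergodic system on a standard probability space. All $\sigma$-algebras are taken modulo null sets. For a random variable $\zeta_0$ write $\zeta_n=\zeta_0\circ T^n$. Fix a $\Lambda$-valued variable $\omega_0$, and write $\omega_i^j=\omega_i\cdots\omega_j$.

We often use Fano's inequality in the following form. Suppose a variable takes $e^{O(n)}$ values, and the conditioning confines it to $e^{\delta n}$ values with probability $1-o(1)$. Then its conditional entropy is at most $\delta n+o(n)$.

A *history* is a $\sigma$-algebra $\mathcal G=\mathcal G_0$ whose translates $\mathcal G_n=T^{-n}\mathcal G_0$ satisfy $\mathcal G_1=\mathcal G_0\vee\sigma(\omega_1)$. Put $h(\mathcal G)=H(\omega_1\mid\mathcal G_0)$. The chain rule and the ergodic theorem give
$$H(\omega_1^n\mid\mathcal G_0)=nh(\mathcal G),\qquad -\tfrac1n\log\mathbb P(\omega_1^n\mid\mathcal G_0)\to h(\mathcal G)\ \text{ a.s.}\tag{2.1}$$
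A *factor* is a $\sigma$-algebra $\mathcal I$ with $T^{-1}\mathcal I=\mathcal I$. The join of a history and a factor is a history. In particular $\mathcal P^{\mathcal I}=\mathcal I\vee\sigma(\omega_{-\infty}^0)$ is a history, and $H(\omega_1^n\mid\mathcal I)=nh(\mathcal P^{\mathcal I})+o(n)$.

**Lemma 2.1.** *Let $\mathcal G$ be a history, let $\zeta_0$ take values in a compact metric space, and let $Q_n$ be a sequence of finite-valued variables. Suppose there are $\mathcal G_j\vee\sigma(Q_n)$-measurable variables $\zeta_{j,n}$ with $\frac1n\sum_{j=0}^{n-1}\mathbb E\operatorname{dist}(\zeta_j,\zeta_{j,n})\to0$. Then*
$$H(\omega_1^n\mid\mathcal G_0,Q_n)\le nH(\omega_1\mid\mathcal G_0,\zeta_0)+o(n).$$

*Proof.* Let $\mathcal Q$ be a finite partition whose boundaries are null for the law of $\zeta_0$. The average over $j<n$ of $\mathbb P(\mathcal Q(\zeta_j)\ne\mathcal Q(\zeta_{j,n}))$ tends to $0$. By the chain rule and Fano's inequality, the left side is at most $nH(\omega_1\mid\mathcal G_0,\mathcal Q(\zeta_0))+o(n)$. Now refine $\mathcal Q$. ∎

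**Lemma 2.2.** *Let $\mathcal G$ be a history, let $S_0$ take values in a compact metric space, and let $\mathcal I=\sigma(S_j:j\in\mathbb Z)$.*

*(a) If $S_0$ is finite-valued, then $h(\mathcal G\vee\mathcal I)\ge h(\mathcal G)-\limsup\frac1nH(S_1^n\mid\mathcal G_0)$.*

*(b) If there are $\mathcal G_0$-measurable $S_j'$ with $\operatorname{dist}(S_j,S'_j)\to0$ in probability as $j\to\infty$, then $h(\mathcal G\vee\mathcal I)=h(\mathcal G)$.*

*Proof.* For (a), fix $K$. Then
$$nH(\omega_1\mid\mathcal G_0,S_{-K}^K)\ge H(\omega_1^n\mid\mathcal G_0,S_{-K}^{n+K})\ge nh(\mathcal G)-H(S_1^n\mid\mathcal G_0)-O(K).$$
Divide by $n$, let $n\to\infty$, and then let $K\to\infty$.

For (b), a finite partition $\mathcal Q$ with null boundaries satisfies $H(\mathcal Q(S_j)\mid\mathcal G_0)\to0$. Apply (a) along a refining sequence of such partitions that generates the Borel sets. ∎

**Lemma 2.3.** *Let $\mathcal H$ be a history containing a factor $\mathcal I$, with $h(\mathcal H)=h(\mathcal P^{\mathcal I})=h'>0$. Let $U=\omega_1^n$ and $Y=\omega_{n+1}^{n+M}$, where $M=O(n)$.*

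*(a) $I(U;Y\mid\mathcal H_0)=o(n)$.*

*(b) Let $\varepsilon<h'$. If $\mathcal U$ is a random set of at most $e^{\varepsilon n}$ words, conditionally independent of $U$ given $(\mathcal H_0,Y)$, then $\mathbb P(U\in\mathcal U)\to0$.*

*(c) Let $K$ be an integer with $Kh'>2\log N$. If $\mathcal W$ is an $\mathcal H_0$-measurable set of $O(N^{2n})$ words, then $\mathbb P(\omega_{n+1}^{n+Kn}\in\mathcal W)\to0$.*

*Proof.* We have $I(U;Y\mid\mathcal H_0)=H(Y\mid\mathcal H_0)-Mh'\le H(Y\mid\mathcal I)-Mh'=o(n)$, which is (a).

The variable $\log\big(\mathbb P(U\mid\mathcal H_0,Y)/\mathbb P(U\mid\mathcal H_0)\big)$ thus has mean $o(n)$. Its negative part has mean at most $1$, so it is $o(n)$ in $L^1$. By (2.1), $\mathbb P(U\mid\mathcal H_0,Y)\le e^{-(h'+\varepsilon)n/2}$ with probability tending to $1$. This gives (b).

Part (c) follows from (2.1) at time $n$, since $\mathcal W$ is $\mathcal H_n$-measurable. ∎

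## 3. The structure theorem

An *affine coordinate* over a history $\mathcal G$ is a bounded real variable $Z_0$ with
$$Z_0=a_1+r_1Z_1,$$
where $a_1,r_1$ are $\mathcal G_1$-measurable and $|r_1|$ lies in a fixed compact subset of $(0,1)$. Put $\chi=-\mathbb E\log|r_1|$. Then $\mathcal G^Z=\mathcal G_0\vee\sigma(Z_0)$ is also a history.

**Theorem 3.1.** *Suppose $h(\mathcal G^Z)>h(\mathcal G)-\chi$. For every $\varepsilon>0$ there are an invertible ergodic extension of the system and a factor $\mathcal I$ of that extension such that*
$$Z_0\text{ is }\mathcal G_0\vee\mathcal I\text{-measurable},\qquad h(\mathcal G\vee\mathcal I)\ge h(\mathcal G^Z)-\varepsilon .$$

We first record some facts about smoothing. Let $G$ be an auxiliary variable, independent of everything else, with density $\psi(w)=\frac2\pi(1+w^2)^{-2}$. For a compactly supported probability measure $\nu$ on $\mathbb R$, a variable $Z$ with law $\nu$, and $y\ne0$, put
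$$u_\nu(x,y)=\int\frac1{|y|}\psi\Big(\frac{x-z}y\Big)d\nu(z),\qquad J_\nu=y\,\partial_x\log u_\nu .$$
Thus $u_\nu(\cdot,y)$ is the density of $Z+yG$. Let $\mathfrak h(\nu,y)$ be its differential entropy, an even function of $y$.

**(J1)** By Bayes' formula, $J_\nu(Z+yG,y)=\mathbb E[(\psi'/\psi)(G)\mid Z+yG]$. If $\Theta$ is affine with slope $c\neq0$, then $J_{\Theta\nu}(\Theta x,cy)=J_\nu(x,y)$.

**(J2)** The functions $\psi',\psi'',w\psi',w\psi''$ are $O(\psi)$. Hence $J_\nu$, $y\partial_xJ_\nu$, $y\partial_yJ_\nu$ and $y\partial_y\log u_\nu$ are bounded by absolute constants. The closure $\mathcal J$ of the functions $J_\nu$ under locally uniform convergence is therefore compact and metrizable.

**(J3)** If $J\in\mathcal J$ does not depend on $x$, then $J=0$. Indeed, $\psi(w+v)\le4(1+v^2)^2\psi(w)$, so every $J\in\mathcal J$ satisfies
$$\Big|\frac1y\int_0^xJ(\xi,y)\,d\xi\Big|\le2\log(2+2x^2/y^2).$$

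**(J4)** As in de Bruijn's identity, $y\,\partial_y\mathfrak h(\nu,y)=-\mathbb E[G\,J_\nu(Z+yG,y)]$. To see this, differentiate $-\mathbb E\log u_\nu(Z+yG,y)$ and use $\int\partial_yu_\nu\,dx=0$. The differentiation is justified by (J2) and $\mathbb E|G|<\infty$.

*Proof of Theorem 3.1.* We may assume $h(\mathcal G)-h(\mathcal G^Z)+\varepsilon<\chi$.

**Step 1: making the contraction ratios known in advance.** Take $L$ large and put $\rho=-e^{-L}$. The group $\mathbb R^*/\rho^{\mathbb Z}$ is a circle, which we identify with $\{1\le|R|<e^L\}$. Extend the system by an independent Haar distributed point $R_0$ of this circle, evolving by
$$R_0r_1=\rho^{m_1}R_1,\qquad m_1\in\{0,1\}.$$
If this extension is not ergodic, then $|r_1|^{2\pi ik/L}$ is a multiplicative coboundary for some integer $k\ne0$. Then $k/L$ is an eigenfrequency of the suspension flow with roof $-\log|r_1|$. This excludes only countably many $L$, which we avoid.

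Since $\mathbb Em_1=\chi/L$, we can choose $L$ with $H(m_1)\le\varepsilon$. Put
$$\mathcal M=\sigma(m_j:j\in\mathbb Z),\qquad \mathcal H=\mathcal G\vee\sigma(R_0)\vee\mathcal M .$$
This is a history. Independence of $R_0$ and Lemma 2.2(a) give
$$h(\mathcal H^Z)\ge h(\mathcal G^Z)-\varepsilon,\qquad h(\mathcal H)-h(\mathcal H^Z)<\chi.\tag{3.1}$$
Let $Z'_n=R_nZ_n$, so that $Z_0'=R_0a_1+\rho^{m_1}Z_1'$. For $j\le n$ we obtain $Z_j'=\Theta_{j,n}(Z_n')$, where $\Theta_{j,n}$ is an $\mathcal H_n$-measurable affine map. Its slope $c_{j,n}$ is $\mathcal M$-measurable, and so is measurable for every $\mathcal H_i$. Write $c_n=c_{0,n}$.

**Step 2: a limit from the remote past.** Let $\nu_j$ be the conditional law of $Z'_j$ given $\mathcal H_j$. Define $\mathcal H_0$-measurable elements of $\mathcal J$ by
$$J^{(\ell)}(x,y)=J_{\nu_{-\ell}}(\Theta_{-\ell,0}x,\ c_{-\ell,0}\,y).$$
For fixed $y$, (J1) gives
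$$J^{(\ell)}(Z_0'+yG,y)=\mathbb E\big[(\psi'/\psi)(G)\ \big|\ \mathcal H_{-\ell},\ Z'_{-\ell}+c_{-\ell,0}\,yG\big].$$
The conditioning $\sigma$-algebras decrease with $\ell$. Indeed, the $\mathcal H_{-\ell}$-measurable map $\Theta_{-\ell-1,-\ell}$ sends the noisy observation for $\ell$ to the one for $\ell+1$. By the reverse martingale theorem, the left side converges almost surely.

By Fubini, almost surely $J^{(\ell)}(x,y)$ converges for every rational $y\ne0$ and almost every $x$. By (J2), $J^{(\ell)}$ converges almost surely in $\mathcal J$. The limit $J$ is $\mathcal H_0$-measurable, and the definition of $J^{(\ell)}$ gives
$$(J\circ T)(x,y)=J(\Theta_{0,1}x,c_1y).\tag{3.2}$$

Define the stationary process $S_j=S_0\circ T^j$ and the $\mathcal H_0^Z$-measurable variables $S_j'$ by
$$S_0(x,y)=J(Z_0'+x,y),\qquad S'_j(x,y)=J_{\nu_0}(Z_0'+c_jx,c_jy).$$
Since $(S'_j\circ T^{-j})(x,y)=J^{(j)}(Z_0'+x,y)$, we have
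$$\operatorname{dist}(S_j,S_j')\to0\quad\text{in probability}.\tag{3.3}$$

**Step 3: $J$ has no periods.** Let $\Pi=\{p:J(\cdot+p,\cdot)=J\}$, a closed subgroup of $\mathbb R$. By (3.2), $\Pi=c_1(\Pi\circ T)$. By ergodicity, $\Pi$ is almost surely trivial, almost surely infinite cyclic, or almost surely $\mathbb R$.

In the cyclic case, the positive generator satisfies $p\circ T=e^{Lm_1}p$. So $p\circ T\ge p$, with strict inequality on a set of positive measure. This contradicts stationarity.

Suppose $\Pi=\mathbb R$. Then $J=0$ by (J3). By (J4), (3.3) and dominated convergence,
$$|\mathbb E\,\mathfrak h(\nu_0,c_{j+1})-\mathbb E\,\mathfrak h(\nu_0,c_j)|\le\int_{e^{-L}}^1\mathbb E|G\,S'_j(yG,y)|\,\frac{dy}y\longrightarrow0 .$$
Hence $\mathbb E\,\mathfrak h(\nu_0,c_n)=o(n)$. Also $\mathfrak h(\nu_n,1)=O(1)$, since $Z'_n$ is bounded. By the data processing inequality,
$$\begin{aligned}n\big(h(\mathcal H)-h(\mathcal H^Z)\big)&=I(\omega_1^n;Z_0'\mid\mathcal H_0)\ge I(\omega_1^n;Z_0'+c_nG\mid\mathcal H_0)\\&=\mathbb E\,\mathfrak h(\nu_0,c_n)-\mathbb E\big[\mathfrak h(\nu_n,1)+\log|c_n|\big]=n\chi+o(n).\end{aligned}$$
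This contradicts (3.1). So $\Pi=\{0\}$.

**Step 4: the factor.** Let $\mathcal I=\mathcal M\vee\sigma(S_j:j\in\mathbb Z)$. By Step 3, $Z_0'$ is the unique $z$ with $J(z+\cdot,\cdot)=S_0$. Thus $Z_0$ is $\mathcal H_0\vee\mathcal I$-measurable. By (3.3), Lemma 2.2(b) and (3.1),
$$h(\mathcal H\vee\mathcal I)=h(\mathcal H^Z\vee\mathcal I)=h(\mathcal H^Z)\ge h(\mathcal G^Z)-\varepsilon .$$

It remains to remove $R_0$ from the conditioning. Given $\mathcal G_j$, knowing $R_0$ to within $1/n$ on the circle determines $R_j$ to within $1/n$. This information has entropy $O(\log n)$, so Lemma 2.1 gives $h(\mathcal G\vee\mathcal I)=h(\mathcal H\vee\mathcal I)$.

The intermediate history $\mathcal G^Z\vee\mathcal I$ therefore has the same entropy. Hence $I(\omega_1^n;Z_0\mid\mathcal G_0\vee\mathcal I)=0$ for every $n$. But $Z_0=a_1+r_1a_2+\cdots$ is determined by $\mathcal G_0$ and $\omega_1^\infty$. So $Z_0$ is $\mathcal G_0\vee\mathcal I$-measurable. ∎

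## 4. A variational principle for fibres

Let $T$ be a homeomorphism of a compact metric space $\Omega$, and let $\omega_0:\Omega\to\Lambda$ be continuous. Let $p$ be a continuous map from $\Omega$ to a metric space. Assume that $p\circ T$ and $(p,\omega_1)$ determine each other, and that the maps $p\circ T^n$ separate points.

Let $g_n$ be continuous functions of $(p,\omega_1^n)$ with $g_{n+m}\le g_n+g_m\circ T^n$. The sequence
$$\Sigma_n=\sup_y\sum_{u\in\omega_1^n(p^{-1}y)}e^{g_n(y,u)}$$
is submultiplicative. Put $P=\lim\frac1n\log\Sigma_n=\inf\frac1n\log\Sigma_n$.

**Lemma 4.1.** *$P$ is the maximum, over ergodic measures $\mu$, of $H_\mu(\omega_1\mid p)+\lim\frac1n\int g_n\,d\mu$.*

*Proof.* Jensen's inequality gives $H_\mu(\omega_1^n\mid p)+\int g_nd\mu\le\log\Sigma_n$, which proves one direction.

Conversely, choose a fibre whose sum is at least $\Sigma_n/2$. Let $\nu_n$ be a probability measure on it with one atom for each word $u$, of mass proportional to $e^{g_n}$. Then $H_{\nu_n}(\omega_1^n)+\int g_nd\nu_n\ge\log(\Sigma_n/2)$. Put $\mu_n=\frac1n\sum_{j<n}T^j\nu_n$.

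The function $\mu\mapsto H_\mu(\omega_1\mid p)$ is the infimum of $-\int\log q(\omega_1\mid p)\,d\mu$ over positive continuous probability kernels $q$. It is therefore concave and upper semicontinuous. On the chosen fibre, $p\circ T^j$ is a function of $\omega_1^j$. Hence
$$H_{\nu_n}(\omega_1^n)\le\sum_{j<n}H_{T^j\nu_n}(\omega_1\mid p)\le nH_{\mu_n}(\omega_1\mid p).$$
Pass to a subsequence along which $\mu_n$ converges to an invariant measure $\mu$. Along it, subadditivity gives $\limsup\frac1n\int g_nd\nu_n\le\lim_m\frac1m\int g_md\mu$ [CFH, Lemma 2.3]. So $\mu$ attains at least $P$.

Finally, $\sigma(p\circ T^n)$ increases to the Borel $\sigma$-algebra, so invariant sets are $p$-measurable modulo $\mu$. Both terms therefore integrate over the ergodic decomposition, and some component attains $P$. ∎

## 5. Proof of Theorem C

We use a standard sublevel set estimate. If $|g^{(k)}|\ge\delta$ on an interval, where $k\ge1$, then $\{|g-c|\le\eta\}$ is covered by $O_k(1)$ intervals of length $O_{k,\delta}(\eta^{1/k})$. By compactness, such a bound holds uniformly, for some $k$, over any compact family of non-constant holomorphic functions on a connected neighbourhood of $[0,1]$.

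Take $\Lambda=\{0,\dots,b-1\}$ and $\beta_i(x)=(x+i)/b$. For a left-infinite word $j$, let $j(n)$ be its last $n$ letters, and put
$$\Gamma_j(x)=\sum_{n\ge1}\lambda^{-n}\big(\phi(\beta_{j(n)}x)-\phi(\beta_{j(n)}0)\big).$$
Since $\lambda b>1$, these functions are holomorphic on a fixed neighbourhood of $[0,1]$ and depend continuously on $j$. From $W\circ\beta_i=\phi\circ\beta_i+\lambda W$ we get
$$(W+\Gamma_j)\circ\beta_u=\text{const}+\lambda^{|u|}(W+\Gamma_{ju}).\tag{5.1}$$

Ren and Shen [RS, Main Theorem and Theorem A] prove that if $W$ is not analytic, then its graph has Hausdorff dimension $D$, and $\Gamma_j'\not\equiv\Gamma_{j'}'$ whenever $j\ne j'$. The latter is their condition (H). So only the upper bounds remain.

The functions $\Gamma_j-\Gamma_{j'}$, where $j,j'$ have different last letters, form a compact family of non-constant functions. Given distinct $u,u'\in\Lambda^n$, remove their common suffix using (5.1). This shows that, uniformly in $j,u,u',c$,
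$$\{|\Gamma_{ju}-\Gamma_{ju'}-c|\le\eta\}\cap[0,1]\text{ is covered by }O(1)\text{ intervals of length }O(b^n\eta^{1/k}).\tag{5.2}$$

**The entropy bound.** On $\Lambda^{\mathbb Z}$ put $x_0=\sum_{n\ge1}\omega_nb^{-n}$, $j=\omega_{-\infty}^0$ and $Z_0=(W+\Gamma_j)(x_0)$. By (5.1), $Z_0$ is an affine coordinate over $\mathcal G=\sigma(j)$ with $\chi=-\log\lambda$. We claim that every ergodic measure satisfies
$$h(\mathcal G^Z)\le\log(b\lambda).\tag{5.3}$$

Suppose not. Since $h(\mathcal G)\le\log b$, Theorem 3.1 gives a factor $\mathcal I$ such that $\mathcal P=\mathcal P^{\mathcal I}$ has positive entropy and $Z_0$ is $\mathcal P_0$-measurable. Take $U,Y,K$ as in Lemma 2.3, with $M$ a large multiple of $n$. Let $U'$ be a conditionally independent copy of $U$ given $(\mathcal P_0,Y)$. By Lemma 2.3(b), $\mathbb P(U=U')\to0$.

Both $(W+\Gamma_j)\circ\beta_U$ and $(W+\Gamma_j)\circ\beta_{U'}$ take the value $Z_0$ on $\beta_Y[0,1]$. This interval contains $x_n$, and both functions oscillate by $O(\lambda^{n+M})$ on it. Subtracting and using (5.1) gives
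$$|(\Gamma_{jU}-\Gamma_{jU'})(x_n)-c(j,U,U')|=O(\lambda^M).$$
If $U\ne U'$ and $M/n$ is large enough, (5.2) places $x_n$ in one of $O(b^{2n})$ intervals of length $b^{-Kn}$ determined by $j$. By Lemma 2.3(c), this also has probability tending to $0$. This contradiction proves (5.3).

**Covering.** Fix $\varepsilon>0$, and apply Lemma 4.1 with $p=(j,Z_0)$ and $g_n=0$. For some $m$, every level set of every $W+\Gamma_j$ meets at most $(b\lambda e^\varepsilon)^m$ closed $b$-adic intervals of level $m$. By compactness, there is $\delta>0$ such that the same holds for all sets $\{|W+\Gamma_j-c|\le\delta\}$.

Let $g$ be Lipschitz, and fix any $j$. For $|u|=q$, (5.1) gives
$$(W-g)\circ\beta_u=\text{const}+\lambda^q(W+\Gamma_{ju})+O(b^{-q}).$$
Thus, if $q$ is large and $\lambda^q\ge2R/\delta$, the preimage under $\beta_u$ of $\{|W-g|\le R\}$ lies in a set $\{|W+\Gamma_{ju}-c|\le\delta\}$. Iterate in blocks of length $m$. If $q\ge n$ and $\lambda^q\ge R$, then the number of level-$q$ intervals that lie in a given level-$n$ interval and meet $\{|W-g|\le R\}$ is
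$$O\big((b\lambda e^\varepsilon)^{q-n}\big).\tag{5.4}$$
The constant depends on $g$ only through its Lipschitz constant. Taking $R=0$ proves the bound for $\{W=g\}$.

Now take $g$ constant, $R=b^{-n}$ and $r=b^{-n-l}$. Let $q\le n+l$ be maximal with $\lambda^q\ge R$. By (5.4), within an $R$-square the graph meets $O((b\lambda e^\varepsilon)^{q-n}b^{n+l-q})$ columns of width $r$. In each column it occupies height $O(\min\{R,\lambda^{n+l}\})=O(R\lambda^{n+l-q})$. The total number of $r$-squares is therefore
$$O\big((b\lambda e^{\varepsilon})^lR/r\big)=O\big((R/r)^{D+\varepsilon/\log b}\big).$$
Let $\varepsilon\to0$. ∎

## 6. Slice pressure and the dimensions of self-affine sets

Assume the SSC from now on. For $\omega\in\Lambda^{\mathbb Z}$, put $x_0=\lim f_{\omega_1^n}(0)$. On pairs consisting of a sequence and a subspace, let $T(\omega,V)=(\text{shift of }\omega,\ A_{\omega_1}^{-1}V)$. We work in one of two settings.

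*Planar setting.* Here $d=2$, $\mathcal V^1=\mathbb{RP}^1$ and $\Omega^1=\Lambda^{\mathbb Z}\times\mathcal V^1$.

*Dominated setting.* By [BG], there are splittings $\mathbb R^d=E^k(\omega)\oplus V^k(\omega)$, with $\dim E^k=k$, having the following properties.

- They are equivariant, nested in $k$, and continuous in $\omega$ and in the matrices.
- $E^k$ depends only on $\omega_1^\infty$. It is within $O(\tau^n)$ of the span of the $k$ longest axes of $A_{\omega_1^n}B(0,1)$.
- $V^k$ depends only on $\omega_{-\infty}^0$. It is within $O(\tau^n)$ of the span of the last $d-k$ right singular vectors of $A_{\omega_{1-n}^0}$.

Let $\Omega^k$ be the graph of $V^k$. Its range $\mathcal V^k$ is the set of *strong stable directions*.

In either setting, apply §4 on $\Omega^k$ with $p=(\omega_{-\infty}^0,x_0+V_0)$ and $g_n=\log\varphi^\sigma(A_{\omega_1^n}|V_n)$. For $0\le\sigma\le d-k$, the resulting pressure is
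$$P_k(\sigma)=\lim_n\frac1n\log\sup_{V\in\mathcal V^k,\,z}\ \sum_{\substack{u\in\Lambda^n\\ f_u(X)\cap(z+V)\ne\emptyset}}\varphi^\sigma(A_u|A_u^{-1}V).$$
For an ergodic measure on $\Omega^k$, put $h=H(\omega_1\mid\omega_{-\infty}^0)$ and $h_F=H(\omega_1\mid p)$. Let $\chi_F$ be the mean of $-\log|\det|$ for the map $\mathbb R^d/V_1\to\mathbb R^d/V_0$ induced by $A_{\omega_1}$. We consider two properties:
$$h_F\le\max\{\varepsilon,\,h-\chi_F\}\quad\text{for all }1\le k<d\text{ and all ergodic measures on }\Omega^k;\tag{$E_\varepsilon$}$$
$$P_k(\sigma)<0\quad\text{for all }1\le k<d\text{ and }(s-k)^+<\sigma\le d-k.\tag{$\star$}$$
We use the interlacing inequality $\alpha_i(A|V)\ge\alpha_{k+i}(A)$, valid when $V$ has codimension $k$.

**Lemma 6.1.** *Assume $(E_\varepsilon)$. Then $P_k(\sigma)<0$ whenever $\sigma>s-k$ and $\sigma\log(1/\max\|A_i\|)>\varepsilon$. In particular, if $(E_\varepsilon)$ holds for all $\varepsilon>0$, then $(\star)$ holds.*

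*Proof.* By Lemma 4.1, $P_k(\sigma)=h_F+\bar g$ for some ergodic measure, where $\bar g=\lim\frac1n\mathbb Eg_n$. The second hypothesis gives $\varepsilon+\bar g<0$. By interlacing, $\varphi^\sigma(A|V)$ times the absolute determinant on the quotient is at most $\varphi^{k+\sigma}(A)$. Hence $h-\chi_F+\bar g\le P_0(k+\sigma)<0$. ∎

**Proposition 6.2.** *Assume $(\star)$. Then $\dim_HX=\dim_{qA}X=s$ and $\dim_AX\le\max\{s,d-1\}$. Also $\overline{\dim}_B(X\cap(z+V))\le(s-k)^+$ for all $V\in\mathcal V^k$ and all $z$.*

*Proof.* **Slices.** Let $\sigma>(s-k)^+$. Stop each branch meeting the slice when the $\lceil\sigma\rceil$-th singular value of $A_u|A_u^{-1}V$ first becomes at most $r$. The corresponding piece of the slice is covered by $O(r^{-\sigma}\varphi^\sigma(A_u|A_u^{-1}V))$ balls of radius $r$. By $(\star)$, the total is $O(r^{-\sigma})$.

**Balls.** Fix a non-integer $\gamma\in(s,d)$ and $\varepsilon>0$. For $0\le k<\gamma$ we have $P_k(\gamma-k)<0$. For $\gamma<k<d$, letting $\sigma\to0$ in $(\star)$ gives $P_k(0)\le0$.

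Put $\mathcal V^0=\{\mathbb R^d\}$ and $\mathcal V^d=\{\{0\}\}$. By compactness, there are $n_0$ and $\delta>0$ such that
$$\sum_{\substack{v\in\Lambda^{n_0}\\ \operatorname{dist}(f_vX,\,z+V)\le\delta}}\varphi^{(\gamma-k)^+}(A_v|A_v^{-1}V)\le\beta\tag{6.1}$$
for all $0\le k\le d$, all $z$, and all $V$ within $\delta$ of $\mathcal V^k$. Here $\beta=1$ if $\gamma>d-1$, and $\beta=e^{\varepsilon n_0}$ otherwise. The case $k=d$ is the SSC.

Let $B$ be a ball of radius $R<1$. Call $u$ *active* if $n_0$ divides $|u|$ and $f_u(X)$ meets $B$. Give it the weight
$$w(u)=\prod_i\min\{\alpha_i(A_u)/R,\,1\}^{\gamma_i}.$$
Call $u$ *regular* if $|u|$ exceeds a large fixed constant and no $\alpha_i(A_u)$ lies in $(R,R/\delta]$.

Let $u$ be regular, with exactly $k$ singular values above $R/\delta$. Let $V$ be the span of its last $d-k$ right singular vectors. Then $V$ is within $\delta$ of $\mathcal V^k$, and $f_u^{-1}(B)$ lies within $\delta$ of a translate of $V$. Put $\sigma=(\gamma-k)^+$, so that $w(u)=R^{-\sigma}\varphi^\sigma(A_u|V)$. Interlacing and submultiplicativity give
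$$w(uv)\le R^{-\sigma}\varphi^\sigma(A_{uv}|A_v^{-1}V)\le w(u)\,\varphi^\sigma(A_v|A_v^{-1}V).$$
By (6.1), the active children of $u$ have total weight at most $\beta w(u)$.

For an irregular word, the children have total weight at most $N^{n_0}w(u)$. Each branch has a bounded number of irregular words, independently of $B$, because singular values decrease geometrically. Consequently
$$\sum w(u)\beta^{-|u|/n_0}=O(1)$$
over any set of active words none of which is a prefix of another.

For $r<R$, stop at the first active $u$ with $\alpha_{\lceil\gamma\rceil}(A_u)\le r$. Then $|u|=O(1+\log(1/r))$. The set $f_u(X)\cap B$ lies in a box with sides $O(\min\{\alpha_i(A_u),R\})$, so it is covered by $O(w(u)(R/r)^\gamma)$ balls of radius $r$. Thus
$$N_r(X\cap B)=O\big(r^{-C\varepsilon}(R/r)^\gamma\big),$$
where $C$ depends only on the system. The factor $r^{-C\varepsilon}$ is absent when $\gamma>d-1$. This proves $\dim_{qA}X\le s$ and $\dim_AX\le\max\{s,d-1\}$.

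**Hausdorff dimension.** By [Kä], there is an ergodic measure on $\Lambda^{\mathbb Z}$ whose contraction exponents $\chi_1\le\dots\le\chi_d$ satisfy $h=\sum s_i\chi_i$. We use Feng's Ledrappier–Young formula [Fe] for the dimension of the law of $x_0$. If $d=2$ and $\chi_1=\chi_2$, it gives $h/\chi_1=s$. In our remaining cases the exponents are distinct, and it gives
$$\sum_{k=1}^d\frac{h_{k-1}-h_k}{\chi_k},\qquad h_k=H(\omega_1\mid\omega_{-\infty}^0,x_0+V^k).$$
Here $V^k$ is the Oseledets subspace of codimension $k$ determined by the past, $h_0=h$, and $h_d=0$.

This expression decreases in each of $h_1,\dots,h_{d-1}$. Lemma 4.1 and $(\star)$ give $h_k\le\sum_{i>k}s_i\chi_i$. So the dimension is at least $\sum s_i=s$. ∎

## 7. The plane

We use the following separation condition.

> $(S_\varepsilon)$ There is $C$ such that the following holds for all large $n$, all lines $F$, all $y\in X$ and all directions $\theta$. For at most $e^{\varepsilon n}$ words $u\in\Lambda^n$, the line $f_u^{-1}F$ passes within $e^{-Cn}$ of $y$ and makes angle at most $e^{-Cn}$ with $\theta$.

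**Proposition 7.1.** *In the planar setting, $(S_\varepsilon)$ implies $(E_\varepsilon)$.*

*Proof.* Suppose an ergodic measure has $h_F>\max\{\varepsilon,h-\chi\}$, where $\chi=\chi_F$. Let $v_0$ be a unit normal depending measurably on $V_0$. Then $Z_0=\langle v_0,x_0\rangle$ is an affine coordinate over $\sigma(\omega_{-\infty}^0,V_0)$ with exponent $\chi$.

Apply Theorem 3.1, and put $\mathcal P=\mathcal P^{\mathcal I}$ and $\mathcal H=\mathcal P\vee\sigma(V_0)$. We obtain that the line $F_0=x_0+V_0$ is $\mathcal H_0$-measurable and that $h(\mathcal H)>\varepsilon$.

**Step 1: $\kappa:=h(\mathcal P)-h(\mathcal H)$ is zero.** In orthonormal frames adapted to $V_n$ and $V_0$,
$$A_{\omega_1^n}=\begin{pmatrix}p_n&q_n\\0&\varrho_n\end{pmatrix}.$$
By the ergodic theorem, there is $\chi'$ such that almost surely
$$|p_n|=e^{-\chi'n+o(n)},\qquad|\varrho_n|=e^{-\chi n+o(n)},\qquad|q_n|\le e^{-\min(\chi,\chi')n+o(n)}.$$
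The inverse of $A_{\omega_1^j}$ sends a line of slope $\delta$ relative to $V_0$ to a line whose slope relative to $V_j$ is
$$\frac{\delta p_j}{\varrho_j-\delta q_j}.\tag{7.1}$$

Suppose first that $\chi\le\chi'$. For any $\eta>0$, let $Q_n$ record $V_0$ to precision $e^{-\eta n}$. By (7.1), Lemma 2.1 applies with $\zeta_0=V_0$. It gives $n\kappa\le H(Q_n)+o(n)\le\eta n+o(n)$. So $\kappa=0$.

Now suppose $g=\chi-\chi'>0$, and let $Q_n$ record $V_0$ to precision $e^{-gn}$. For $|\delta|\le e^{-gn}$, the slopes (7.1) tend to $0$ uniformly in $j\le(1-\eta)n$, for every $\eta>0$. Lemma 2.1 gives
$$I(\omega_1^n;V_0\mid\mathcal P_0,Q_n)=o(n).\tag{7.2}$$
The long axis of $A_{\omega_1^n}B(0,1)$ is within $e^{-gn+o(n)}$ of $V_0$, so $H(Q_n\mid\omega_1^n)=o(n)$. Since $I(\omega_1^n;V_0\mid\mathcal P_0)=n\kappa$, it follows that
$$H(Q_n\mid\mathcal P_0)=n\kappa+o(n).\tag{7.3}$$
Let $\tilde\omega$ be a conditionally independent copy of $\omega_1^\infty$ given $\mathcal H_0$. By (7.2), (7.3) and conditional independence,
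$$I(\omega_1^n,\tilde\omega_1^n;V_0\mid\mathcal P_0)\le n\kappa+o(n).\tag{7.4}$$

Since $h(\mathcal H)>0$, (2.1) shows that the two sequences differ almost surely. By the SSC, they code distinct points of $F_0$. The points $f_{\omega_1^n}(0)$ and $f_{\tilde\omega_1^n}(0)$ converge to these points and lie within $e^{-\chi n+o(n)}$ of $F_0$. They therefore determine $V_0$ to that precision.

Put $n'=\lfloor n\chi/g\rfloor$. Then $H(Q_{n'}\mid\omega_1^n,\tilde\omega_1^n)=o(n)$, and (7.3) and (7.4) give $n'\kappa\le n\kappa+o(n)$. Since $\chi>g$, again $\kappa=0$.

**Step 2.** Lemma 2.3 now applies to $\mathcal H$. Take $U,Y,K$ as there, with $M$ a large multiple of $n$. Let $U'$ be a conditionally independent copy of $U$ given $(\mathcal H_0,Y)$. Since $F_0$ is $\mathcal H_0$-measurable, both lines $f_U^{-1}F_0$ and $f_{U'}^{-1}F_0$ meet $f_Y(X)$.

If their angle is at most $e^{-Cn}$, then $(S_\varepsilon)$ places $U$ in a set of at most $e^{\varepsilon n}$ words determined by $(F_0,Y,U')$. By Lemma 2.3(b), this has probability tending to $0$.

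Otherwise, $x_n$ lies within $O(e^{Cn}\operatorname{diam}f_Y(X))$ of their intersection. This is one of at most $N^{2n}$ points determined by $F_0$. By the SSC, distinct cylinders of length $Kn$ are at distance at least $e^{-O(Kn)}$. So, if $M/n$ is large enough, the intersection point determines $\omega_{n+1}^{n+Kn}$. By Lemma 2.3(c), this case also has probability tending to $0$, a contradiction. ∎

The next lemma uses higher-order transversality, as in [Ho].

**Lemma 7.2.** *For $B_i$ as in Theorem A, almost every $(\lambda,t)$ satisfies $(S_\varepsilon)$ for every $\varepsilon>0$.*

*Proof.* Fix $\varepsilon$ and a compact set of parameters. Implied constants below do not depend on $C$. Put $\eta=e^{-Cn}$, and suppose more than $e^{\varepsilon n}$ words satisfy the conditions in $(S_\varepsilon)$ for some $F,y,\theta$.

**Four words.** Fix an integer $K>(2\log N)/\varepsilon$. For large $n$, our set contains words $u_0,\dots,u_3$ such that the lengths $m_i$ of the longest common prefixes of $u_i$ and $u_0$ satisfy
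$$m_1<m_2<m_3\le m_1+K.$$
Otherwise every path in the prefix tree would have at most $2\lceil n/K\rceil$ branching vertices. The tree would then have at most $N^{2\lceil n/K\rceil}\le e^{\varepsilon n}$ leaves.

**Eliminating the lines.** Write $F=\{\langle v,\cdot\rangle=a\}$ with $|v|=1$, and let $v'$ be a unit normal to $\theta$. There are numbers $c_i$ with $e^{-O(n)}\le|c_i|\le1$ such that
$$A_{u_i}^{\mathsf T}v=c_iv'+O(\eta),\qquad\langle v,f_{u_i}(0)\rangle+c_i\langle v',y\rangle=a+O(\eta).$$
The matrix $D_i=(A_{u_0}^{\mathsf T})^{-1}A_{u_i}^{\mathsf T}$ does not depend on $(\lambda,t)$, and $|D_iv-(c_i/c_0)v|\le\eta e^{O(n)}$. Hence $c_i/c_0$ is within $\eta^{1/2}e^{O(n)}$ of the real part $1+\delta_i$ of an eigenvalue of $D_i$.

Let $e\in\mathbb R^3$ be the unit vector in the direction of $\delta=(\delta_1,\delta_2,\delta_3)$, or a fixed unit vector if $\delta=0$. The four words leave at most eight possibilities for $e$. With $d_i=f_{u_i}(0)-f_{u_0}(0)$,
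$$\big|\langle v,d_i\rangle+e_i\,|\delta|\,c_0\langle v',y\rangle\big|\le\eta^{1/2}e^{O(n)}\qquad(i=1,2,3).$$
So the $3\times3$ matrix with rows $(d_i,e_i)$ has determinant of size at most $\eta^{1/2}e^{O(n)}$.

Deleting the common prefix $w$ of the four words divides this determinant by $\det A_w$, which has size $e^{-O(n)}$. We may thus assume $m_1=0$, and the determinant $\Delta(\lambda,t)$ still satisfies
$$|\Delta(\lambda,t)|\le\eta^{1/2}e^{O(n)}.\tag{7.5}$$

**The determinant is not identically zero.** Let $w_i$ be the prefix of $u_0$ of length $m_i$. The lowest-order term of $d_i$ in $\lambda$ is $\lambda^{m_i}B_{w_i}z_i$, where $z_i$ is a difference of two distinct translation variables. For $i<j$, write $w_j=w_iw$ with $w$ nonempty. Then
$$\det(d_i,d_j)=\lambda^{m_i+m_j}\det(B_{w_i})\det(z_i,B_wz_j)+\text{higher-order terms}.$$
The leading coefficient is a nonzero polynomial in $t$. This is clear if $z_i,z_j$ are independent variables. If $z_i=\pm z_j$, it holds because $B_w$ is not scalar.

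The three orders $m_i+m_j$ are distinct, so the three minors are linearly independent. Hence $\Delta\not\equiv0$.

**Measure estimate.** This argument also applies to infinite words. So all the functions $\Delta$ lie in one compact family of nonzero holomorphic functions on $\{|\lambda|<1\}\times\mathbb C^{2N}$. By compactness, near each real parameter each of them has a directional derivative of bounded order that is bounded away from zero.

The sublevel estimate of §5 and Fubini now give $c>0$ such that $\{|\Delta|\le\zeta\}$ has measure $O(\zeta^c)$ in our compact parameter set, uniformly in $\Delta$. By (7.5), the condition fails at level $n$ on a set of measure at most $8N^{4n}e^{-cCn/2+O(n)}$. This is summable when $C$ is large. Apply Borel–Cantelli, and then take countably many $\varepsilon$ and compact sets. ∎

*Proof of Theorem A.* Combine Lemma 7.2, Proposition 7.1, Lemma 6.1 and Proposition 6.2. Almost every tuple of matrices has no scalar product, so the last assertion follows by Fubini. ∎

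## 8. Higher dimensions

Let $\angle(V,F)$ be the least angle between nonzero vectors of $V$ and $F$. We use the following condition on the matrices alone.

> $(T_\varepsilon)$ There is $C$ such that the following holds for all large $n$ and all nonzero subspaces $V,F$ with $\dim V+\dim F=d$. At most $e^{\varepsilon n}$ words $u\in\Lambda^n$ satisfy $\angle(A_u^{-1}V,F)\le e^{-Cn}$.

In the plane, $(T_\varepsilon)$ implies $(S_\varepsilon)$.

**Proposition 8.1.** *In the dominated setting, $(T_\varepsilon)$ implies $(E_\varepsilon)$.*

*Proof.* Fix an ergodic measure, with exponents $\chi_1<\dots<\chi_d$, and put $\chi_0=0$. Write $x=x_0$. Let $\pi^k$ be the orthogonal projection with kernel $V^k$, and put $h_k=H(\omega_1\mid\omega_{-\infty}^0,\pi^kx)$. The $h_k$ decrease and $h_0=h$. It therefore suffices to show that $h_k>\varepsilon$ implies $h_k\le h_{k-1}-\chi_k$.

Suppose this fails for some $k$. The coordinate of $x$ along a unit vector in $V^{k-1}\cap(V^k)^\perp$ is an affine coordinate over $\sigma(\omega_{-\infty}^0,\pi^{k-1}x)$ with exponent $\chi_k$. Theorem 3.1 gives $\mathcal P=\mathcal P^{\mathcal I}$ such that
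$$\pi^kx\text{ is determined by }(\mathcal P_0,\pi^{k-1}x),\qquad h':=H(\omega_1\mid\mathcal P_0,\pi^{k-1}x)>\varepsilon.\tag{8.1}$$

Let $[z]_t$ be the cell containing $z$ in a grid of mesh $e^{-t}$. By the SSC, there is $\theta\in(0,1/\chi_k)$ such that $[x]_t$ determines $w=\omega_1^{\lfloor\theta t\rfloor}$ for large $t$. Let $E$ be the span of the $k-1$ longest axes of $A_wB(0,1)$. It is within $O(\tau^{\theta t})$ of $E^{k-1}$. Let $\xi$ be a unit normal to the hyperplane $E+V^k$.

Fix $\eta>0$ with $\tau^\theta<e^{-\eta}$ and $(1+\eta)\chi_{k-1}<\chi_k$. Put $t'=(1+\eta)t$ and $m=\lfloor t'/\chi_k\rfloor$.

**Step 1: one normal direction.** We show that
$$H\big([\langle\xi,x\rangle]_{t'}\mid\mathcal P_0,[x]_t\big)=o(t).\tag{8.2}$$
Let $Q=[\pi^kx]_t$. Given $\mathcal P_j$, it determines $(\pi^{k-1}x)\circ T^j$ to precision $e^{-t+\chi_{k-1}j+o(t)}$. This tends to $0$ uniformly for $j\le m$. Lemma 2.1 gives $H(\omega_1^m\mid\mathcal P_0,Q)\le mh'+o(t)$. By (8.1),
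$$I(\omega_1^m;\pi^kx\mid\mathcal P_0,Q)=o(t).$$
This remains true if we also condition on the prefix $w$ of $\omega_1^m$. Since $\langle\xi,x\rangle$ is determined by $(\mathcal P_0,w,\pi^kx)$, we obtain
$$H([\langle\xi,x\rangle]_{t'}\mid\mathcal P_0,w,Q)\le H([\langle\xi,x\rangle]_{t'}\mid\mathcal P_0,\omega_1^m,Q)+o(t).$$

To bound the right side, take any $\tilde x\in f_{\omega_1^m}(X)$ with $[\pi^k\tilde x]_t=Q$. Write $x-\tilde x=e+v$ with $e\in E^{k-1}$ and $v\in V^{k-1}$. Equivariance gives $|v|\le e^{-t'+o(t)}$. Thus $|\pi^ke|=O(e^{-t})$, and uniform transversality gives $|e|=O(e^{-t})$. Therefore
$$|\langle\xi,x-\tilde x\rangle|\le O(\tau^{\theta t}e^{-t})+|v|\le e^{-t'+o(t)}.$$
So the right side is $o(t)$. Given $(\mathcal P_0,[x]_t)$, the pair $(w,Q)$ takes $O(1)$ values. This proves (8.2).

**Step 2: all normal directions.** Let $\pi_{E^\perp}$ be the orthogonal projection onto $E^\perp$, and put $q=\dim E^\perp$. We show that
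$$H\big([\pi_{E^\perp}x]_{t'}\mid\mathcal P_0,[x]_t\big)=o(t).\tag{8.3}$$
Fix $\delta>0$, and put $n=\lfloor\delta t\rfloor$ and $U=\omega_{1-n}^0$. Let $Y=\omega_1^M$, where $M=O(t)$ is so large that $\operatorname{diam}f_Y(X)\le e^{-t'}$. Replace $x$ by a point $y\in f_Y(X)$ depending only on $Y$. This changes the entropies in (8.2) and (8.3) by $O(1)$.

Take conditionally independent copies $U^1,\dots,U^q$ of $U$ given $(\mathcal P_{-n},Y)$. They give subspaces $V(i)=A_{U^i}^{-1}V^k_{-n}$, and unit normals $\xi^i\in E^\perp$ to $E+V(i)$.

For each $i$, choose a unit vector $z_i\in E^\perp$ orthogonal to $\xi^1,\dots,\xi^{i-1}$, as a function of these vectors and $E$. Then
$$\sin\angle\big(V(i),E+\mathbb Rz_i\big)\le|\langle\xi^i,z_i\rangle|.$$
Apply $(T_\varepsilon)$ and Lemma 2.3(b) at time $-n$, noting that $h(\mathcal P)\ge h'>\varepsilon$. With probability tending to $1$, all these angles exceed $e^{-Cn}$. The vectors $\xi^i$ then form a basis of $E^\perp$ with determinant at least $(e^{-Cn}/2)^q$ in absolute value.

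On this event, the cells $[\langle\xi^i,y\rangle]_{t'}$ confine $[\pi_{E^\perp}y]_{t'}$ to $e^{O(n)}$ values. Using (8.2) for each copy gives
$$H\big([\pi_{E^\perp}y]_{t'}\mid\mathcal P_{-n},U^1,\dots,U^q,[y]_t\big)\le O(n)+o(t),$$
where the constant in $O(n)$ does not depend on $\delta$.

Both cells in this expression are functions of $Y$. By conditional independence and Lemma 2.3(a),
$$I(Y;U^1,\dots,U^q\mid\mathcal P_{-n})\le q\,I(Y;U\mid\mathcal P_{-n})=o(t).$$
We may therefore delete $U^1,\dots,U^q$ from the conditioning at a cost of $o(t)$. Enlarging $\mathcal P_{-n}$ to $\mathcal P_0$ only decreases the entropy. Since $\delta$ was arbitrary, (8.3) follows.

**Step 3.** The spaces $E$ and $V^{k-1}$ are complementary and uniformly transverse. So $\pi^{k-1}x$ and $[\pi_{E^\perp}x]_{t'}$ confine $[x]_{t'}$ to $O(1)$ values. By (8.3), the function
$$a(t)=H([x]_t\mid\mathcal P_0,\pi^{k-1}x)$$
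satisfies $a((1+\eta)t)\le a(t)+o(t)$. Hence $a(t)=o(t)$ along a geometric sequence. But $[x]_t$ determines $w$, so $a(t)\ge\lfloor\theta t\rfloor h'$. This is a contradiction. ∎

**Lemma 8.2.** *For each $\varepsilon>0$, the tuples satisfying $(T_\varepsilon)$ are dense among tuples of invertible contractions.*

*Proof.* We first find a nonempty open set $\mathcal O\subset GL_d(\mathbb R)^N$ such that, for $B\in\mathcal O$, large $n$, and all complex subspaces $V,F$ of complementary dimensions,
$$\#\{u\in\Lambda^n:V\cap B_uF\ne0\}\le e^{\varepsilon n}.\tag{8.4}$$

**Wronskians.** Identify $\mathbb C^d$ with the binary forms of degree $d-1$. For a subspace $V$ of dimension $j\in(0,d)$, let $z(V)\subset\mathbb{CP}^1$ be the zero set of its Wronskian, a nonzero form of degree $j(d-j)$. This set has at most $d^2$ points, depends continuously on $V$, and is $SL_2$-equivariant.

If the orders of vanishing of elements of $V$ at $p$ are $a_1<\dots<a_j$, then the Wronskian vanishes there to order $\sum(a_i-i+1)$. Thus $z(V)=\{p\}$ forces every element of $V$ to vanish at $p$ to order at least $d-j$. For complementary dimensions, $z(V)=\{\infty\}$ and $z(F)=\{0\}$ therefore imply $V\cap F=0$.

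By compactness, there are open discs $\Delta_0\ni0$ and $\Delta_\infty\ni\infty$, with disjoint closures, such that the open sets
$$\mathcal C_0=\{F:z(F)\subset\Delta_0\},\qquad\mathcal C_\infty=\{V:z(V)\subset\Delta_\infty\}$$
satisfy $V\cap F=0$ whenever $V\in\mathcal C_\infty$ and $F\in\mathcal C_0$ have complementary dimensions.

**Ping-pong.** Choose $g_i\in SL_2(\mathbb R)$ and pairwise disjoint closed discs $\Delta_i^+\subset\Delta_0$ and $\Delta_i^-\subset\Delta_\infty$ such that $g_i$ maps the complement of $\Delta_i^-$ into $\Delta_i^+$. For each point $p$ and length $\ell$, at most one word $w\in\Lambda^\ell$ has $g_wp\notin\Delta_0$. The matrices $B_i$ representing the $g_i$ on forms thus have two properties:

- each $B_i$ maps $\overline{\mathcal C_0}$ into $\mathcal C_0$;
- for every $F$, all but at most $d^2$ words $w\in\Lambda^\ell$ satisfy $B_wF\in\mathcal C_0$.

The same holds for the inverses and $\mathcal C_\infty$. Fix $\ell>(2\log d)/\varepsilon$. By compactness of the Grassmannians, these properties persist on a neighbourhood $\mathcal O$ of $(B_i)$.

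For tuples in $\mathcal O$, at most $N^\ell d^{2n/\ell}$ words of length $n$ have $B_wF\notin\mathcal C_0$. The same bound holds for $B_w^{-1}V\notin\mathcal C_\infty$. If $V\cap B_uF\ne0$, then every splitting $u=u'u''$ has $B_{u'}^{-1}V\notin\mathcal C_\infty$ or $B_{u''}F\notin\mathcal C_0$. Split at the shortest prefix with $B_{u'}^{-1}V\in\mathcal C_\infty$, if there is one. This bounds the count in (8.4) by $(n+2)N^{2\ell+1}d^{2n/\ell}$, and proves (8.4).

**Galois conjugation.** Consider tuples $A$ over $\mathbb Q(\sqrt2)$ whose Galois conjugate lies in $\mathcal O$. They are dense, because the two real embeddings map $\mathbb Q(\sqrt2)$ densely into $\mathbb R^2$. Extending the conjugation to an automorphism of $\mathbb C$ shows that $A$ also satisfies (8.4). We show that such a tuple of contractions satisfies $(T_\varepsilon)$.

Fix $k=\dim F$ and put $m=4^d$. Consider the $m$-tuples of matrices $(M_i)$ for which some complex $V,F$ of dimensions $d-k,k$ satisfy $V+M_iF\ne\mathbb C^d$ for every $i$. Since Grassmannians are projective, these tuples form the common zero set of a fixed finite family of integer polynomials.

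Suppose more than $e^{\varepsilon n}$ words satisfy $\angle(A_u^{-1}V,F)\le e^{-Cn}$. Among them choose $u_1,\dots,u_m$ whose exterior powers $\bigwedge^kA_{u_i}$ span the same linear space as the exterior powers of all these words. Non-transversality is a linear equation in $\bigwedge^kA_u$. So by (8.4), one of our polynomials is nonzero at $(A_{u_i})$.

Its value lies in $\mathbb Q(\sqrt2)$, with denominator and conjugate bounded by $e^{O(n)}$. Its absolute value is therefore at least $e^{-O(n)}$. On the other hand, multiplying each $A_{u_i}$ on the right by a rotation through an angle at most $e^{-Cn}$ puts the tuple in the zero set. So the value is $O(e^{-Cn})$. For large $C$ this is impossible. ∎

*Proof of Theorem B.* Work in either setting of §6. For $j\ge1$, let $\mathcal O_j$ be the set of systems with the SSC such that
$$P_k\big(\min\{(s-k)^++1/j,\ d-k\}\big)<0\qquad\text{for all }1\le k<d.$$
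Each $\Sigma_n$ is jointly upper semicontinuous in $\sigma$ and the system. Hence so is $P_k=\inf\frac1n\log\Sigma_n$. The affinity dimension is continuous in the matrices [FS]. So $\mathcal O_j$ is open.

Near any given system, choose $\varepsilon<j^{-1}\log(1/\max\|A_i\|)$ uniformly. By Lemma 8.2 and Proposition 7.1 or 8.1, systems satisfying $(E_\varepsilon)$ are dense there. By Lemma 6.1 they lie in $\mathcal O_j$. So $\mathcal O_j$ is dense.

The residual set $\bigcap_j\mathcal O_j$ satisfies $(\star)$, and Proposition 6.2 completes the proof. ∎
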